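\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lem}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{assumption}[proposition]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\rH}{\mathrm H}
\newcommand{\rG}{\mathrm G}
\newcommand{\bT}{\mathbf T}
\newcommand{\bM}{\mathbf M}
\newcommand{\bk}{\mathbf k}
\newcommand{\bj}{\mathbf j}
\newcommand{\bka}{\boldsymbol\kappa}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
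\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\sE}{\mathsf E}
\newcommand{\sF}{\mathsf F}
\newcommand{\sn}{\mathsf n}
\newcommand{\cyc}{\varepsilon_{\mathrm{cyc}}}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title{Bounding triple product Selmer groups without self-duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the tensor product of three Hida families, together with the cyclotomic variable. Under certain assumptions on the residual representations, we show that the characteristic ideal of the balanced Selmer group divides the four-variable $p$-adic $L$-function. One linear factor is lost in a case which the parity conjecture excludes. It follows that the Bloch--Kato Selmer group of a non-self-dual twist of a balanced triple product is zero when the corresponding critical $L$-value is nonzero.
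\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main result}

Let $f_1,f_2,f_3$ be newforms of weights $k_i\geq2$, levels $N_i$ and characters $\chi_i$, with $p$-adic Galois representations $V_i$. For a Dirichlet character $\chi$ and an integer $j$, put $V=V_1\otimes V_2\otimes V_3\otimes\chi(j)$. Then $L(V,0)$ is a value of the triple product $L$-function of \cite{Gar87,PSR87}. It is a balanced critical value if
\begin{equation}\label{eq:critical}
\max_ik_i\leq j\leq k_1+k_2+k_3-\max_ik_i-2.
\end{equation}
In this range the Bloch--Kato conjecture predicts that $L(V,0)\neq0$ implies $\rH^1_f(\Q,V)=0$.

Liu \cite{Liu16,Liu19} proved such an implication for twisted triple products of elliptic curves, and Wang \cite{Wan} treated the split case. See \cite{DR17,BSV22} for unbalanced weights. These works rest on diagonal cycles, so they require $V\simeq V^\vee(1)$. This leaves out the non-central critical values, the twists by general Dirichlet characters, and cyclotomic Iwasawa theory. For one modular form and for two, these are covered by the theorems of Kato \cite{Kato04} and of Kings--Loeffler--Zerbes \cite{KLZ17}. In this article we treat three.

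As $\chi$ is arbitrary, we may assume that each $f_i$ has minimal level among its twists. Let $N$ be the least common multiple of the $N_i$ and the conductor of $\chi$. Fix a prime $p\geq7$ not dividing $N$; characters of $p$-power conductor will appear as points of weight space. Let $O$ be the ring of integers of a sufficiently large finite extension of $\Q_p$, with residue field $\F$. Put $\Lambda=O[[(1+p\Z_p)^4]]$, with maximal ideal $\fm$. Write $z^{\bk_1},z^{\bk_2},z^{\bk_3},z^{\bj}$ for the four tautological characters, extended to $\Z_p^\times$ so that they are congruent to $z^{k_1},z^{k_2},z^{k_3},z^j$. Let $\bar\rho_i$ be the residual representation of $V_i$, and put $\bar T=\bar\rho_1\otimes\bar\rho_2\otimes\bar\rho_3\otimes\chi(j)$.

\begin{assumption}\label{as:main}
The following conditions hold.
\begin{description}
\item[(A1)] Each $f_i$ is ordinary at $p$, and the two Jordan--H\"older factors of $\bar\rho_i|_{\rG_{\Q_p}}$ are distinct.
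\item[(A2)] In suitable bases, the image of $\rG_{\Q^{\mathrm{ab}}}$ under $(\bar\rho_1,\bar\rho_2,\bar\rho_3)$ contains $\SL_2(\F_p)^3$.
\item[(A3)] We have $p\nmid v^2-1$ for all primes $v\mid N$, and $\bar\rho_i$ has conductor $N_i$. Every ordinary deformation of $\bar\rho_i$ to $\F[\epsilon]/(\epsilon^2)$ with constant determinant, unramified outside $N_ip$, is trivial.
\item[(A4)] No Jordan--H\"older factor of $\bar T|_{\rG_{\Q_p}}$ is $\F$ or $\F(1)$.
\end{description}
\end{assumption}

By (A3), the Hida family through $f_i$ has coefficients in $\Lambda$ (\S\ref{ss:admissible}). Let $\bT_i$ be its Galois representation, with unramified line $\bT_i^+$ at $p$. Put
\begin{align*}
\bT&=\bT_1\otimes\bT_2\otimes\bT_3\otimes\chi\cyc^{\bj},\\
\Fil^+\bT&=(\bT_1^+\otimes\bT_2^+\otimes\bT_3+\bT_1^+\otimes\bT_2\otimes\bT_3^++\bT_1\otimes\bT_2^+\otimes\bT_3^+)\otimes\chi\cyc^{\bj}.
\end{align*}
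Consider the classes in $\rH^1(\Q,\Hom(\bT,\mu_{p^\infty}))$ that are unramified outside $p$ and die in $\rH^1(\Q_p,\Hom(\Fil^+\bT,\mu_{p^\infty}))$. Let $\cX$ be the Pontryagin dual of this Selmer group.

A point $x\colon\Lambda\to\overline\Q_p$ is \emph{critical} if it takes $\bk_i,\bj$, up to characters of finite order, to integers satisfying \eqref{eq:critical}. We write $V_x$ for the specialization of $\bT$. In \S\ref{ss:padic} we recall the $p$-adic $L$-function $\cL_\phi\in\Lambda$, which interpolates the values $L(V_x,0)$. It depends on a test function $\phi$ at the primes dividing $N$. If $N$ is square-free and $\chi=\chi_i=1$, then for the standard $\phi$ it is, up to a unit, the primitive function of Hsieh--Yamana \cite{HY}. Greenberg's main conjecture \cite{Gre94} predicts that the primitive function generates the characteristic ideal of $\cX$.

Put $\mu=\chi^2\chi_1\chi_2\chi_3$, $\bka=2\bj+4-\bk_1-\bk_2-\bk_3$ and $\nu=\mu\cyc^{\bka-2}$, so that $\bT\simeq\bT^\vee(1)\otimes\nu$. Let $\pi$ generate the ideal of $\Lambda$ spanned by the values of $\nu-1$. Either $\pi$ is a unit, or it is a regular parameter which cuts out the self-dual locus. In the second case the self-dual critical points that are crystalline at $p$ share a root number. We call $\bT$ \emph{exceptional} if $\pi$ is not a unit, this root number is $+1$, and $\dim_\F\cX/\fm\cX$ is odd. According to the parity conjecture, this never happens.

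\begin{theorem}\label{th:main}
Under Assumption \ref{as:main}, the $\Lambda$-module $\cX$ is torsion. For every test function $\phi$, the characteristic ideal of $\cX$ divides $\cL_\phi$ in $\Lambda$ if $\bT$ is not exceptional, and divides $\pi\cL_\phi$ if it is.
\end{theorem}

\begin{corollary}\label{co:bk}
Keep Assumption \ref{as:main}, and let $x$ be a critical point. Suppose that $V_x\not\simeq V_x^\vee(1)$, or that $\bT$ is not exceptional.
\begin{enumerate}
\item If $L(V_x,0)\neq0$, then $\rH^1_f(\Q,V_x)=\rH^1_f(\Q,V_x^\vee(1))=0$.
\item Along the cyclotomic line through $x$, the function $\cL_\phi$ vanishes at $x$ to order at least $\dim\rH^1_f(\Q,V_x)$.
\end{enumerate}
In the remaining case, the order in \textup{(2)} is at least $\dim\rH^1_f(\Q,V_x)-1$.
\end{corollary}

\begin{corollary}\label{co:elliptic}
Let $E_1,E_2,E_3$ be elliptic curves over $\Q$ without complex multiplication, pairwise non-isogenous over $\overline\Q$. Put $\mathsf M=\mathsf h^1(E_1)\otimes\mathsf h^1(E_2)\otimes\mathsf h^1(E_3)(2)$. There is a set $\mathcal P$ of primes of density one with the following properties.
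\begin{enumerate}
\item Let $\chi$ be a Dirichlet character with $\chi^2\neq1$ and $L(\mathsf M\otimes\chi,0)\neq0$. Then $\rH^1_f(\Q,\mathsf M_p\otimes\chi)=0$ for all but finitely many $p\in\mathcal P$ with $\chi(p)=\pm1$. The same holds if the order and the conductor of $\chi$ are powers of $p\in\mathcal P$.
\item Suppose that the $E_i$ are semistable and $p\in\mathcal P$. Then the cyclotomic $p$-adic $L$-function of $\mathsf M$ vanishes at the center to order at least $r=\dim\rH^1_f(\Q,\mathsf M_p)$, unless $r$ is odd and the root number is $+1$. In that case the order is at least $r-1$.
\end{enumerate}
\end{corollary}

\begin{remark}
We do not construct an Euler system. At weights where $L(V,0)$ is not critical, we restrict a Klingen Eisenstein class on a Siegel threefold to a product of two modular curves. This gives a class in $\rH^1(\Q,V)$, and we compute its logarithm at $p$ (Theorem \ref{th:reciprocity}). An Euler system would require bounds for the denominators of the Eisenstein class as its weight and character vary, and we have none. Instead we keep the Eisenstein class fixed and deform $f_2,f_3$ at Taylor--Wiles primes. The denominators do not depend on the new variables, while the Selmer group depends on them generically (Proposition \ref{pr:generic}). So the denominators can be cancelled.
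\end{remark}

\begin{remark}
Extensions arising from Eisenstein cohomology go back to Harder. The idea of pulling back Eisenstein classes from a Siegel threefold to bound Selmer groups is due to Sangiovanni Vincentelli and Skinner \cite{SS}, who treat the adjoint of a modular form. As we recall, they have also proposed the triple product as a further example; we know of no written account. Related constructions and reciprocity laws are in \cite{BS26,HKM26,LZ}. A local condition of rank five is predicted by \cite{LZ20}. Our use of $p$-adic primitives follows \cite{Col96,BDP13}. Patching over auxiliary primes comes from \cite{TW95}, and was applied to Euler systems by Sweeting \cite{Swe}.
\end{remark}

\begin{remark}
We do not prove the opposite divisibility, and we say nothing at non-ordinary primes. The method also does not reach the cubic fields of \cite{Liu19}, because one of the three factors has to be singled out.
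\end{remark}

\subsection{Outline of the article}

In \S\ref{ss:2} we study how Selmer complexes vary at Taylor--Wiles primes, and deduce a criterion for divisibility (Theorem \ref{th:criterion}). In \S\ref{ss:3} we construct the cohomology classes and prove the reciprocity law. In \S\ref{ss:4} we combine the two.

\subsection{Notation and conventions}

\begin{itemize}
\item Assumption \ref{as:main} is in force throughout.
\item Frobenius elements are geometric. At a good prime $v$, Frobenius has trace $a_v(f_i)$ on $V_i$, and acts on $\chi$ by $\chi(v)$. The cyclotomic character $\cyc$ has Hodge--Tate weight $1$.
\item For a free module $T$, we write $T^\vee$ for the linear dual.
\item We use the models of modular curves and Siegel threefolds in which Fourier expansions at the standard cusp are rational. Thus the $f_i$-part of $\rH^1$ of a modular curve is $V_i\otimes\chi_i^{-1}$.
\item We write $e=\lim_sU_p^{s!}$ for the ordinary projector, applied in all variables.
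\end{itemize}

\section{Taylor--Wiles primes and Galois cohomology}\label{ss:2}

\subsection{Admissible primes}\label{ss:admissible}

By (A2), we may fix $\gamma\in\rG_{\Q^{\mathrm{ab}}}$ with residual image
\[(-1,\ \diag(2,\tfrac12),\ \diag(2,\tfrac12)).\]
Its eigenvalues on $\bar T$ are $-4,-1,-\frac14$. None of them is $1$, since $p\geq7$.

\begin{definition}
A prime $\ell$ is \emph{$n$-admissible} if $\ell\equiv1\bmod Np^n$ and some Frobenius at $\ell$ has the same residual image as $\gamma$. We put $\Delta_\ell=(\Z/\ell)^\times\otimes\Z/p^n$, and regard a generator of this group as part of the data. An \emph{admissible set} is a finite set $Q$ of $n$-admissible primes, for some $n\geq1$. We put $\Delta_Q=\prod_{\ell\in Q}\Delta_\ell$ and $\Lambda_Q=\Lambda[\Delta_Q]$, and also write $Q$ for the product of the primes in $Q$.
\end{definition}

Let $i\in\{2,3\}$, or let $i=1$ and $Q=\emptyset$. Let $\Lambda_i\subset\Lambda$ be the $i$-th weight algebra. Consider the ordinary deformations of $\bar\rho_i$ with determinant $\chi_i\cyc^{1-\bk_i}$ that are unramified outside $N_ipQ$, and on which inertia at $\ell\in Q$ acts through $\Delta_\ell$. At such $\ell$ they are sums of two characters. So their universal ring is a $\Lambda_i[\Delta_Q]$-algebra, and by (A3) it is a quotient of $\Lambda_i[\Delta_Q]$.

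Now take the ordinary $\Lambda_i$-adic forms of tame level $N_iQ$ on which the diamond operators at $Q$ act through $\Delta_Q$. Localize at $\bar\rho_i$, with its ordinary line, and at $U_\ell\equiv2$ for $\ell\in Q$. This module is nonzero and free over $\Lambda_i[\Delta_Q]$, by Hida theory and \cite{TW95}. The universal ring surjects onto its Hecke algebra, after twisting by a square root of the character at $Q$. Hence both rings equal $\Lambda_i[\Delta_Q]$, and the module has rank one.

Let $\bT_{i,Q}$ be the universal deformation, where $\Delta_Q$ acts by diamond operators. Put
\[\bT_Q=\bT_1\otimes\bT_{2,Q}\otimes\bT_{3,Q}\otimes\chi\cyc^{\bj},\]
a free $\Lambda_Q$-module of rank $8$.

Let $v\mid N$. By (A3) and the minimality of $N_i$, the restriction of $\bT_{i,Q}$ to inertia at $v$ is constant in the family. It has finite image of order prime to $p$, or it is unipotent and nontrivial modulo the maximal ideal. As $p\geq7$, the inertia invariants and coinvariants of $\bT_Q$ are free and commute with base change.

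\subsection{Selmer complexes}

Define a submodule of rank five by
\[\Fil^\sharp\bT_Q=\Fil^+\bT_Q+\bT_1^+\otimes\bT_{2,Q}\otimes\bT_{3,Q}\otimes\chi\cyc^{\bj},\]
and put $\gr\bT_Q=\Fil^\sharp\bT_Q/\Fil^+\bT_Q$. For $?\in\{+,\sharp\}$, let $C^?(\bT_Q)$ be the Selmer complex \cite{Nek06} with the local condition $\Fil^?$ at $p$ and the unramified condition at $v\mid N$. No condition is needed at $\ell\in Q$, where the local cohomology vanishes by the choice of $\gamma$. Put $r=\dim_\F\cX/\fm\cX$.

\begin{lem}\label{le:matrix}
There is an $r\times(r+1)$ matrix $A_Q^\sharp$ over $\Lambda_Q$, with first $r$ columns $A_Q^+$, such that the following hold after any base change.
\begin{enumerate}
\item The complex $C^?(\bT_Q)$ is given by $A_Q^?$ in degrees $1,2$. The entries of $A_Q^+$ lie in the maximal ideal.
\item The right kernel of $A_Q^?$ is the Selmer group $\rH^1_?(\Q,\bT_Q)\subset\rH^1(\Q,\bT_Q)$. The left kernel is the Selmer group of $\bT_Q^\vee(1)$ for the dual conditions.
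\item On the right kernel of $A_Q^\sharp$, the last coordinate is the map to $\rH^1(\Q_p,\gr\bT_Q)\simeq\Lambda_Q$.
\end{enumerate}
Moreover, $\cX$ is the cokernel of $A_\emptyset^+$. Any choice of $A_Q^\sharp$ lifts to a choice of $A^\sharp_{Q\cup\{\ell\}}$.
\end{lem}

\begin{proof}
The complexes are perfect, commute with base change, and are dual to the corresponding complexes for $\bT_Q^\vee(1)$ \cite[Chapters 6, 7]{Nek06}. Since $\bar T$ is irreducible, their residual cohomology lies in degrees $1,2$. Complex conjugation has trace zero, so the Euler characteristic formula gives $h^1-h^2=0$ for $+$ and $h^1-h^2=1$ for $\sharp$. By (A4), there is no local $\rH^0$ or $\rH^2$ at $p$ for any step of the filtrations. This gives (2), and shows that $\mathrm R\Gamma(\Q_p,\gr\bT_Q)\simeq\Lambda_Q[-1]$. Now take a minimal complex for $C^+$, and use the triangle $C^+\to C^\sharp\to\mathrm R\Gamma(\Q_p,\gr\bT_Q)$. The last two assertions follow from duality and the uniqueness of minimal complexes.
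\end{proof}

\subsection{The Bockstein pairing at a new prime}

Let $Q$ be a set of $n$-admissible primes. Let $B$ be a finite Gorenstein local $\Lambda_Q$-algebra killed by $p^n$. Put $T=\bT_Q\otimes B$, define $T_i$ similarly, and fix $?\in\{+,\sharp\}$.

For an $n$-admissible $\ell\notin Q$, map $\Lambda_{Q\cup\{\ell\}}$ to $B[\epsilon]/(\epsilon^2)$ by sending the generator of $\Delta_\ell$ to $1+\epsilon$. The matrix $A^?_{Q\cup\{\ell\}}$ becomes $A^?_Q+\epsilon A_\ell$. For $c$ and $c'$ in the right and left kernels of $A_Q^?$ over $B$, put
\[\beta_\ell(c,c')=c'A_\ell c\in B.\]

\begin{proposition}\label{pr:bockstein}
Let $c_1,\dots,c_k$ be elements of the right kernel that are residually linearly independent. Let $c'_1,\dots,c'_k$ be elements of the left kernel, not all residually zero. Let $J\subset B$ be the ideal generated by the sums $\sum_i\beta_\ell(c_i,c'_i)$, as $\ell$ varies. Then $\pi\in J$. If moreover $k=1$ and $J\neq B$, then some isomorphism between the residual representations of $T$ and $T^\vee(1)$ carries the residual class of $c_1$ to that of $c_1'$.
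\end{proposition}

\begin{proof}
Let $\Sigma$ be the set of primes dividing $NpQ$, and let $\rG_\Sigma$ be the Galois group of the maximal extension unramified outside $\Sigma$ and $\infty$. Represent $c=(c_i)$ and $c'=(c_i')$ by cocycles with values in $T^k$ and $T^\vee(1)^k$. As $\gamma-1$ is invertible on both modules, we may assume $c(\gamma)=c'(\gamma)=0$. Write $\beta_\ell=\sum_i\beta_\ell(c_i,c_i')$.

The module $\fa=\ad^0T_2\oplus\ad^0T_3$ acts on $T$. This gives a pairing $T^k\times T^\vee(1)^k\to\fa^\vee(1)$.

\emph{Step 1.} We claim that $c\cup c'=d\theta$ for a cochain $\theta\colon\rG_\Sigma\to\fa^\vee(1)$.

The class of $c\cup c'$ vanishes at primes in $Q$, where $c$ is trivial. It vanishes at $v\mid N$, where $c$ and $c'$ are unramified. Let $\mathfrak b\subset\fa$ be the stabilizer of the ordinary lines, which preserves $\Fil^?T$. At $p$ the class comes from $\rH^2(\Q_p,(\fa/\mathfrak b)^\vee(1))$. This group is dual to $\rH^0(\Q_p,\fa/\mathfrak b)$, which is zero by (A1). Finally, the locally trivial part of $\rH^2(\rG_\Sigma,\fa^\vee(1))$ is dual to the locally trivial part of $\rH^1(\rG_\Sigma,\fa)$. The latter vanishes, because the universal rings in \S\ref{ss:admissible} equal $\Lambda_i[\Delta_Q]$. The claim follows.

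\emph{Step 2.} Let $\xi_\ell$ be the $\fa$-valued cocycle describing the first-order deformation attached to $\ell$. The pairing $\beta_\ell$ is the connecting map for this deformation followed by global duality. So it is given by the Cassels--Tate formula (see \cite{Fla90,MS}):
\begin{equation}\label{eq:ct}
\pm\beta_\ell=\sum_{v\in\Sigma\cup\{\ell\}}\inv_v(h_v\cup c'-\xi_\ell\cup\theta).
\end{equation}
Here $c+\epsilon h_v$ is a local cocycle of the deformation that satisfies the local condition. In particular $dh_v=-\xi_\ell\cup c$.

The term at $v$ does not depend on $h_v$. If we add a local coboundary $da$ to $\xi_\ell$, we may replace $h_v$ by $h_v-ac$, and the cocycle in \eqref{eq:ct} changes by $-d(a\cup\theta)$. So the term at $v$ depends only on the class of $\xi_\ell$ in $\rH^1(\Q_v,\fa)$.

\emph{Step 3.} Let $\mathbb L$ be the field cut out by $T_1,T_2,T_3$, the twisting character and $\mu_{Np^n}$. Take $\tau_1,\tau_2\in\rG_{\mathbb L}$, and let $\tau$ be their commutator. Choose a finite Galois extension containing $\mathbb L$ through which $c,c',\theta$ and all cocycles $\rG_\Sigma\to\fa^\vee(1)$ factor. Choose primes $\ell,\ell'$ with Frobenius elements $\gamma,\tau\gamma$ in this extension. They are $n$-admissible.

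Normalize the generators of $\Delta_\ell$ and $\Delta_{\ell'}$ by the same primitive $p^n$-th root of unity. Then $\xi_\ell$ and $\xi_{\ell'}$ take the same value $Z\in\fa$ on the corresponding generators of tame inertia. Each component of $Z$ is $\pm\frac12\diag(1,-1)$ in an eigenbasis of $\gamma$.

Every cocycle $\eta\colon\rG_\Sigma\to\fa^\vee(1)$ satisfies $\eta(\tau\gamma)=\eta(\gamma)$. By global reciprocity, the localization of $\xi_\ell-\xi_{\ell'}$ at $\Sigma$ is therefore orthogonal to all $\eta$. By Poitou--Tate duality, it is the localization of a class in $\rH^1(\rG_\Sigma,\fa)$. That class defines deformations as in \S\ref{ss:admissible} with constant $\Lambda_i[\Delta_Q]$-structure, so it is zero. By Step 2, the terms at $v\in\Sigma$ in \eqref{eq:ct} are the same for $\ell$ and $\ell'$.

At $\ell$ and $\ell'$ the cocycles $c,c'$ vanish, and we may take $h_v=0$. The two remaining terms are $\theta(\gamma)(Z)$ and $\theta(\tau\gamma)(Z)$, up to a common sign. From $d\theta=c\cup c'$ we get $\theta(\tau\gamma)=\theta(\tau)+\theta(\gamma)$, and then
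\begin{equation}\label{eq:commutator}
\beta_{\ell'}-\beta_\ell=\pm\theta(\tau)(Z)=\pm\bigl(\langle Zc(\tau_1),c'(\tau_2)\rangle-\langle Zc(\tau_2),c'(\tau_1)\rangle\bigr).
\end{equation}

\emph{Step 4.} Assume $J\neq B$, and work modulo $J$. Let $M\subset T^k\oplus T^\vee(1)^k$ be the span of the values of $(c,c')$ on $\rG_{\mathbb L}$. It is Galois stable.

By (A2), the group $\mathrm{Gal}(\mathbb L/\Q)$ has a central element acting by $-1$ on $T$ and on $T^\vee(1)$. So restriction to $\mathbb L$ is injective on residual $\rH^1$. As $\bar T$ is absolutely irreducible, $M$ surjects onto $T^k$. Its projection to $T^\vee(1)^k$ is residually nonzero.

By \eqref{eq:commutator}, $M$ is isotropic for the form $\langle Zm_1,m_2'\rangle-\langle Zm_2,m_1'\rangle$. The same holds with $Z$ replaced by any Galois conjugate, and these span $\fa$ by (A2). So it holds for an element of $\ad^0T_2$ that is invertible on $T$. Hence $M$ contains no nonzero element $(0,m')$. Thus $M$ is the graph of a residually nonzero equivariant map $T^k\to T^\vee(1)^k$, which carries $c$ to $c'$ on $\rG_{\mathbb L}$.

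Some component of this map is an isomorphism $T\simeq T^\vee(1)=T\otimes\nu^{-1}$. By Schur's lemma for $\rG_{\Q^{\mathrm{ab}}}$ it is a scalar. So $\nu=1$ modulo $J$, and both assertions follow.
\end{proof}

\subsection{Patching}

A \emph{Taylor--Wiles system} of size $m$ is a sequence of ordered sets $Q_n$ of $m$ $n$-admissible primes, where $n$ runs through an infinite set. The ring $R=\Lambda[[t_1,\dots,t_m]]$ maps onto $\Lambda_{Q_n}$, with $1+t_i$ going to the $i$-th generator. The kernels tend to zero. Lift the matrices $A^?_{Q_n}$ to $R$. As $R$ is compact, we may pass to a subsequence along which they converge to matrices $A^?$.

We \emph{enlarge} the system by adding primes to each $Q_n$, lifting the matrices, and passing again to a subsequence. Setting the new variables to zero recovers the old matrices. Below, $O'$ denotes a complete discrete valuation ring with finite residue field and uniformizer $\varpi$.

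\begin{lem}\label{le:enlarge}
Let $x\colon R\to B_0$ be a local homomorphism, where $B_0$ is $O'$ or $O'[s]/(s^2)$. Let $c_i,c_i'$ lie in the right and left kernels of $x(A^?)$, subject to the residual conditions of Proposition \ref{pr:bockstein}. Assume one of the following:
\begin{enumerate}
\item $x(\pi)\neq0$;
\item $\pi$ is not a unit, $k=1$, and the residual classes of $c_1$ and $c_1'$ are not proportional.
\end{enumerate}
Then the system has an enlargement by one prime such that $\sum_ic_i'\,\frac{\partial A^?}{\partial t_{m+1}}(x,0)\,c_i\neq0$.
\end{lem}

\begin{proof}
In case (1), let $B=B_0/\varpi^a$, with $a$ so large that $\pi\neq0$ in $B$. In case (2), let $B$ be the residue field. For large $n$, the map $R\to B$ factors through $\Lambda_{Q_n}$, and $A^?_{Q_n}$ and $A^?$ have the same image. Proposition \ref{pr:bockstein} gives $J\neq0$. So for each such $n$ there is a prime for which the sum is nonzero in the finite ring $B$. This persists in the limit.
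\end{proof}

\begin{lem}\label{le:parity}
If a local homomorphism $x\colon R\to O'$ kills $\pi$, then the corank of $x(A^+)$ is congruent to $r$ modulo $2$.
\end{lem}

\begin{proof}
For given $a$ and large $n$, the representation $\bT_{Q_n}\otimes O'/\varpi^a$ is symplectically self-dual, with self-dual local conditions. As $p$ is odd, its Cassels--Tate pairings are alternating \cite{Fla90,MS}. So for $0<b<a$, an even number of elementary divisors of $x(A^+)$ equal $\varpi^b$. No elementary divisor is a unit, and the lemma follows.
\end{proof}

Put $\pi_0=\pi$ if $\pi$ is not a unit and $r$ is odd, and $\pi_0=1$ otherwise. By Lemma \ref{le:parity}, we may write $\det A^+=\pi_0D$ with $D\in R$. Let $\fd$ be the greatest common divisor of the $r\times r$ minors of $A^\sharp$ in the factorial ring $R$.

\begin{proposition}\label{pr:generic}
There is a Taylor--Wiles system such that $D\notin\fm R$ and $\fd$ divides $\pi_0$.
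\end{proposition}

\begin{proof}
\emph{Step 1.} Choose a system for which the corank $\varrho$ of $A^+$ over the domain $R/\fm R$ is minimal. Choose a local homomorphism $x\colon R/\fm R\to\F[[z]]$ that preserves the rank. Both kernels of $x(A^+)$ are saturated of rank $\varrho$.

Suppose that $\varrho\geq2$, or that $\varrho=1$ and $\pi$ is a unit. Then Lemma \ref{le:enlarge} applies to suitable $c_1,c_1'$. It gives an enlargement in which the derivative of $A^+$ is nonzero as a map from the kernel to the cokernel. The corank drops, which is a contradiction. With Lemma \ref{le:parity}, we conclude that $\varrho=0$ if $\pi_0=1$, and $\varrho=1$ otherwise. In the first case $D\notin\fm R$.

\emph{Step 2.} Suppose that $\pi_0\neq1$ and $D\in\fm R$. Since $\pi$ is a regular parameter, we can lift $x$ to $\tilde x\colon R\to B_0=\F[[z]][s]/(s^2)$, sending $\pi$ to $z^as$ and the other parameters to their old values. Then $\tilde x(\det A^+)=0$.

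Over $B_0[1/z]$, both kernels of $\tilde x(A^+)$ are therefore free of rank one. Increasing $a$ rescales $s$. So for large $a$ they have generators $c,c'$ that are defined over $B_0$ and residually nonzero. The adjugate of $\tilde x(A^+)$ is $cc'$ times a unit of $B_0[1/z]$. Lemma \ref{le:enlarge}(1) gives an enlargement with $\frac{\partial\det A^+}{\partial t_{m+1}}(\tilde x,0)\neq0$. As $\tilde x(\pi\fm)=0$, the new $D$ is not in $\fm R$.

\emph{Step 3.} The property $D\notin\fm R$ persists under enlargement. Among the systems having it, choose one for which $\fd$ has least order at the maximal ideal of $R$.

Suppose that $\fd\nmid\pi_0$. Then $\fd$ and $D$ have a common prime factor, which divides neither $p$ nor $\pi$. So there is $x\colon R\to O'$, of characteristic zero, with $x(\fd)=0$ and $x(\pi)\neq0$. Let $K$ and $K'$ be the right and left kernels of $x(A^\sharp)$. They have ranks $h+1$ and $h$ for some $h\geq1$.

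Every primitive element of $K\otimes K'$ has the form $\sum c_i\otimes c_i'$ as in Lemma \ref{le:enlarge}. So after finitely many enlargements, the derivatives of $A^\sharp$ in the new variables span the dual of $(K\otimes K')[1/p]$. In the regular local ring of $R[1/p]$ at $(x,0)$, the matrix $A^\sharp$ is then equivalent to the sum of an identity matrix and an $h\times(h+1)$ matrix whose entries are part of a regular system of parameters. The maximal minors of such a matrix have no common factor.

Thus the new $\fd$ does not vanish at $(x,0)$. When the new variables are set to zero, it becomes a proper divisor of the old $\fd$. This contradicts minimality.
\end{proof}

\subsection{A criterion for divisibility}

Let $\mathcal Y$ be a set of $O$-algebra homomorphisms $y\colon\Lambda\to O$, equipped with positive integers $h(y)$, such that
\begin{equation}\label{eq:dense}
\bigcap_{y\in\mathcal Y}(\ker y+p^{h(y)}\Lambda)=0.
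\end{equation}
Put $T_{Q,y}=\bT_Q\otimes_{\Lambda,y}O$.

\begin{theorem}\label{th:criterion}
Let $\cL_Q\in\Lambda_Q$ be given for all admissible $Q$. Suppose that for each $y\in\mathcal Y$ there is an integer $c(y)$ with the following property. For every $Q$, there are $z\in\rH^1_\sharp(\Q,T_{Q,y})$ and $\cL'\in O[\Delta_Q]$ such that $\cL'\equiv y(\cL_Q)\bmod p^{h(y)}$ and the last coordinate of $z$ divides $p^{c(y)}\cL'$.

Take a system as in Proposition \ref{pr:generic}, and let $\cL_\infty\in R$ be a limit point of lifts of the $\cL_{Q_n}$. Then $D$ divides $\cL_\infty$.
\end{theorem}

No bound on $c(y)$ is required.

\begin{proof}
By Cramer's rule, $y(\det A_Q^+)$ divides the product of the last coordinate of $z$ with any maximal minor of $y(A_Q^\sharp)$. Fix $y$ and a maximal minor $a$ of $A^\sharp$. Passing to the limit along a subsequence, we find $\cL'_\infty\in O[[t_1,\dots,t_m]]$ with
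\[\cL_\infty'\equiv y(\cL_\infty)\bmod p^{h(y)},\qquad y(D)\mid p^{c(y)}y(a)\cL'_\infty.\]
Since $D\notin\fm R$, the series $y(D)$ is coprime to $p$, and we may cancel $p^{c(y)}$. Hence the image of $a\cL_\infty$ in $R/D$ lies in $(\ker y,p^{h(y)})(R/D)$ for all $y$.

We may assume that $D$ is not a unit. By Weierstrass preparation, $R/D$ is finite free over a power series ring over $\Lambda$. So \eqref{eq:dense} gives $D\mid a\cL_\infty$. This holds for all $a$, and $D$ is coprime to $\fd$.
\end{proof}

\section{A reciprocity law for Klingen Eisenstein classes}\label{ss:3}

\subsection{The $p$-adic $L$-function}\label{ss:padic}

For an integer $\kappa$, consider the functions $\mathsf f$ on the adelic group $\GSp_6$ satisfying
\begin{equation}\label{eq:section}
\mathsf f\left(\begin{pmatrix}A&*\\0&\lambda\,{}^{\mathrm t}\!A^{-1}\end{pmatrix}g\right)
=\chi\Bigl(\frac{\det A^2}{\lambda^3}\Bigr)\,(\chi_1\chi_2\chi_3)\Bigl(\frac{\det A}{\lambda}\Bigr)\,\Bigl|\frac{\det A^2}{\lambda^3}\Bigr|^{\kappa/2}\mathsf f(g).
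\end{equation}
Let $\phi$ be a Schwartz function on $\prod_{v\mid N}\Sym_3(\Q_v)$ with algebraic values in $O$. There is a unique section $\mathsf f_\phi$ at the primes dividing $N$ which is supported in the big cell and has $B$-th Whittaker coefficient $\phi(B)$.

Let $\GL_2^{(3)}\subset\GSp_6$ be the group of triples with equal determinants. We call $\phi$ a \emph{test function} if the integral upper triangular subgroup of $\GL_2^{(3)}$ acts on $\mathsf f_\phi$ through the same character as on $f_1\otimes f_2\otimes f_3$. Fix a power $N_\phi$ of $N$ such that $\mathsf f_\phi$ has principal level $N_\phi$.

For a symmetric $3\times3$ matrix $B$, write $n_1,n_2,n_3$ for the diagonal entries, and $b_{12},b_{13},b_{23}$ for twice the other entries. Let $F_{B,v}\in\Z[X]$ be the polynomial part of the Siegel series at $v$. It is zero unless $B$ is half-integral at $v$. If $B$ is positive definite with $n_i\in p\Z$ and $b_{ik}\in\Z_{(p)}^\times$, put
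\[\mathbf c(B)=\phi(B)\,b_{23}^{\bj-\bk_1}b_{13}^{\bj-\bk_2}b_{12}^{\bj-\bk_3}\prod_{v\nmid Np}F_{B,v}(\mu(v)v^{-\bka})\in\Lambda.\]
Otherwise put $\mathbf c(B)=0$. Let $\cG=\sum_B\mathbf c(B)q_1^{n_1}q_2^{n_2}q_3^{n_3}$.

On ordinary $\Lambda$-adic forms of tame level $N_\phi$, let $\lambda_i$ be the trace to level $N_i$ followed by the coefficient of the Hida family of $f_i$. It takes values in $\Lambda$, by \S\ref{ss:admissible}.

\begin{proposition}[Hsieh--Yamana]\label{pr:hy}
The series $e\cG$ is an ordinary $\Lambda$-adic form in each variable. At a critical point, it is obtained from a Siegel Eisenstein series with section $\mathsf f_\phi$ at $N$ by restriction to $\GL_2^{(3)}$, differential operators, and holomorphic and ordinary projection. Put $\cL_\phi=(\lambda_1\otimes\lambda_2\otimes\lambda_3)(e\cG)$. For critical $x$ with $\kappa\geq2$, we have
\[x(\cL_\phi)=C_x\cdot\frac{L_p(\Fil^+V_x,0)}{\varepsilon_p(\Fil^+V_x)L_p((\Fil^+V_x)^\vee,1)}\cdot L^{(Np)}(V_x,0)\cdot\prod_{v\mid N}Z_v(x,\phi).\]
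Here $C_x\neq0$ is an explicit product of Gamma factors, volumes and inverse modified Petersson norms, and $Z_v$ is the local zeta integral of $\mathsf f_\phi$ against the new vectors.
\end{proposition}

\begin{proof}
Suppose first that $N$ is square-free, $\chi=\chi_i=1$, and $\phi$ is the characteristic function of the half-integral matrices. Then $\cG$ is the series of \cite[\S1]{HY}, and the statement is their Theorem A together with its proof in \cite[\S\S6, 7]{HY}. In this case $\cL_\phi$ differs from their primitive function by a unit.

The proof consists of the factorization of the Fourier coefficients and of Garrett's integral into local terms, and of the evaluation of these terms. The terms at $p$ and $\infty$ \cite[\S\S2, 4]{HY} involve no condition on the tame level, and the unramified terms are those of \cite{PSR87}. For general data, the terms at $N$ are $\phi(B)$ and $Z_v$ by definition. So the same argument applies.
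\end{proof}

\begin{lem}\label{le:test}
Given $x$ as above, there is a test function $\phi$ with $\prod_{v\mid N}Z_v(x,\phi)\neq0$.
\end{lem}

\begin{proof}
We follow \cite[\S3]{PSR87}. The integral $Z_v$ pairs the section with a nonzero Whittaker function over the open orbit of $\GL_2^{(3)}$ on the Lagrangian Grassmannian. The big cell is dense, so it contains a point of this orbit where the Whittaker function is nonzero. Take a section supported in a small neighborhood of that point. Then average it over the integral upper triangular subgroup against the required character. This preserves the big cell and does not change the integral.
\end{proof}

\subsection{Auxiliary level and the reciprocity law}

Let $H=\GL_2\times_{\mathbb G_m}\GL_2\subset\GSp_4$, with the two factors indexed by $2$ and $3$. Let $Q$ be admissible. We define two Shimura surfaces for $H$, writing $a_i,d_i$ for the diagonal entries in the $i$-th factor.
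\begin{itemize}
\item The surface $Y'_Q$ has level $\Gamma_1(N_\phi)^2$ away from $Q$. At $\ell\in Q$ its level consists of the elements of $\Gamma_0(\ell^2)^2$ with $a_2\equiv d_3\bmod\ell$.
\item The surface $Y_Q$ has level $\Gamma_1(N_2)\times\Gamma_1(N_3)$ away from $Q$. At $\ell\in Q$ its level consists of the elements of $\Gamma_0(\ell)^2$ with $a_2/d_3$ trivial in $\Delta_\ell$.
\end{itemize}
Both are geometrically connected. Forms on $Y'_Q$ have Fourier coefficients over $\Z_p[\zeta]$, where $\zeta$ is a universal primitive $Q$-th root of unity. Let $\pr_Q$ be the operator $U_Q\otimes U_Q$, followed by the trace to $Y_Q$ and the localization of \S\ref{ss:admissible} in both factors. It acts on integral forms and on integral \'etale cohomology.

The surface $Y_Q$ is the quotient by $\Delta_Q^2$ of the product of the two modular curves of \S\ref{ss:admissible} and the $\Delta_Q$-subextension of $\Q(\mu_Q)$. So the freeness in \S\ref{ss:admissible} has two consequences.

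First, the localized module $\bM_Q$ of ordinary $\Lambda$-adic forms on $Y_Q$ is free of rank one over $\Lambda_Q$. The trace identifies its $\Delta_Q$-coinvariants with the module $\bM_{Q,0}$ of level $\Gamma_0(Q)^2$. We fix an isomorphism $\bM_Q\simeq\Lambda_Q$.

Second, for integer weights $k_2,k_3>2$, the localized $\rH^2$ of $Y_{Q,\overline\Q}$ with coefficients $\Sym^{k_2-2}\boxtimes\Sym^{k_3-2}$ over $O$ is the specialization of
\begin{equation}\label{eq:h2}
\bT_{2,Q}\otimes\bT_{3,Q}\otimes(\chi_2\chi_3)^{-1}.
\end{equation}
The twist at $Q$ is the one with unramified determinant, because $a_2/d_3$ is trivial on the center.

For an integer $\delta\geq1$ whose prime factors lie in $Q$, let $B_\delta$ be $B$ with its lower right $2\times2$ block multiplied by $\delta$. Put
\[\cG_{Q,\delta}=\sum_B\mathbf c(B_\delta)\zeta^{b_{23}}q_1^{n_1}q_2^{n_2}q_3^{n_3}.\]
Let $g_Q\in\GSp_4(\mathbb A_f)$ be the upper unipotent element with block $\left(\begin{smallmatrix}0&1/\ell\\1/\ell&0\end{smallmatrix}\right)$ at each $\ell\in Q$, trivial elsewhere. A matrix multiplication shows that conjugation by $g_Q^{-1}$ carries the level of $Y'_Q$ at $\ell$ into the Siegel parahoric subgroup.

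Up to a unit and a rescaling of $q_1$, we obtain $\cG_{Q,\delta}$ in place of $\cG$ by applying $U_\delta$ and then $g_Q$ to the Eisenstein series. This only changes its section at $Q$. So the first two assertions of Proposition \ref{pr:hy} hold for $e\cG_{Q,\delta}$, which is a form on $Y'_Q$ in the last two variables. We put
\[\cL_{Q,\delta}=\pr_Q(\lambda_1e\cG_{Q,\delta})\in\bM_Q\simeq\Lambda_Q.\]

For a point $y\colon\Lambda\to O$ given by integers $(k_1,k_2,k_3,j)$, define $\kappa,u_2,u_3,w$ by
\[k_1=\kappa+u_2+u_3,\qquad k_i=\kappa+u_i-w-1\quad(i=2,3),\qquad j=2\kappa+u_2+u_3-w-3.\]
This is a unimodular affine change of coordinates, and $\kappa$ is the value of $\bka$.

\begin{definition}
Put $h(y)=\min(\kappa,u_2,u_3)-10-3(w+1)$. We call $y$ \emph{geometric} if $w\geq1$ and $h(y)\geq1$.
\end{definition}

Every integer point is a $p$-adic limit of geometric points with $h(y)\to\infty$. So the geometric points satisfy \eqref{eq:dense}. At such a point, $\Fil^\sharp$ is exactly the part with positive Hodge--Tate weights, and $\gr$ has weight $w+1$.

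\begin{theorem}\label{th:reciprocity}
Let $y$ be geometric. There is an integer $c(y)$ with the following property. For every admissible $Q$, there is an $O[\Delta_Q]$-linear map
\[\Log\colon\rH^1(\Q_p,\gr T_{Q,y})\to O[\Delta_Q],\]
and for every $\delta$ there is a class $z_{Q,\delta}\in\rH^1_\sharp(\Q,T_{Q,y})$, such that
\[\Log(z_{Q,\delta})\equiv p^{c(y)}\,y(\cL_{Q,\delta})\mod p^{c(y)+h(y)}.\]
\end{theorem}

The rest of this chapter contains the proof. We fix $y$. A constant, or a bound on denominators, may depend on $y$ and $\phi$. It does not depend on $Q$ or $\delta$, except in Step 3 of \S\ref{ss:proof}.

\subsection{The Klingen Eisenstein series}

Take the holomorphic Siegel Eisenstein series of degree three and weight $\kappa$, with the section $\mathsf f_\phi$ at $N$ and the spherical section at all other primes, including $p$. It converges absolutely. Suitably normalized, it has algebraic Fourier coefficients $c(B)$ with bounded denominators, and for $B>0$,
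\[c(B)=\phi(B)(4\det B)^{\kappa-2}\prod_{v\nmid N}F_{B,v}(\mu(v)v^{-\kappa});\]
see \cite{Shi97}. By \cite{BSY92}, there is a polynomial $P(B;X_2,X_3)$, congruent to $(b_{12}X_2+b_{13}X_3)^{u_2+u_3}$ modulo $n_1$, with the following property. The series
\[\sum_Bc(B)P(B;X_2,X_3)\,q_1^{n_1}\cdot q_2^{n_2}q_{23}^{b_{23}}q_3^{n_3}\]
is a modular form of weight $k_1$ in $q_1$, and a Siegel modular form of weight $\det^\kappa\otimes\Sym^{u_2+u_3}$ in the other variables. Apply $\lambda_1e$ in the first variable. This is a multiple of the Petersson product with the newform $f_{1,y}$. We obtain a Siegel modular form
\[\sE=\sum_{S=(n_2,b,n_3)}\mathbf a(S)\,q_2^{n_2}q_{23}^bq_3^{n_3}\]
of level prime to $p$. Let $a(S)$ be the coefficient of $X_2^{u_2}X_3^{u_3}$ in $\mathbf a(S)$, divided by $\binom{u_2+u_3}{u_2}$.

By the pullback formula \cite{Gar84,BSY92,Shi97}, $\sE$ is a Klingen Eisenstein series. Restricting \eqref{eq:section} to the Klingen Levi subgroup shows that its inducing datum is $\mu|\cdot|^{\kappa-2}\rtimes(\sigma^\vee\otimes\chi^{-1}|\cdot|^{1-\kappa/2})$, where $\sigma$ is the unitary representation of $f_{1,y}$.

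For $v\nmid N$, let $\alpha,\beta$ be the Hecke roots of $f_{1,y}$ at $v$, and put $\eta=\chi\chi_2\chi_3$. The Hecke polynomial $P_v$ of $\sE$ is then the monic polynomial with roots
\begin{equation}\label{eq:roots}
\eta(v)\alpha,\qquad\eta(v)\beta,\qquad\eta\mu^{-1}(v)v^{\kappa-2}\alpha,\qquad\eta\mu^{-1}(v)v^{\kappa-2}\beta.
\end{equation}
We have $P_v(U_v)\sE=0$, where $U_v$ replaces $\mathbf a(S)$ by $\mathbf a(vS)$.

Let $V_p$ be the operator raising all the variables $q$ to the $p$-th power. Put $\sE'=\prod_\rho(1-\rho V_p)\sE$, the product over the roots of $P_p$, and write $\mathbf a'(S)$, $a'(S)$ for its coefficients. Since $U_pV_p=1$, we have $U_p^4\sE'=P_p(U_p)\sE=0$.

\begin{lem}\label{le:congruence}
Modulo $p^{h(y)}$, the form $\delta^{w+1}y(\lambda_1e\cG_{Q,\delta})$ is congruent to both
\[e\sum_{p\nmid b}a(\delta S)b^{-w-1}\zeta^bq_2^{n_2}q_3^{n_3}\qquad\text{and}\qquad e\sum_{p^4\nmid b}a'(\delta S)b^{-w-1}\zeta^bq_2^{n_2}q_3^{n_3}.\]
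The same holds with $\zeta$ replaced by $1$.
\end{lem}

\begin{proof}
We work modulo $p^{h'}$, where $h'=h(y)+3(w+1)$. Let $S=(n_2,b,n_3)$ with $p\nmid b$, and let $0\leq s\leq4$. Consider the matrices $B$ with lower block $p^sS$, where $n_1,n_2,n_3$ are divisible by a sufficiently high power of $p$. Such a $B$ contributes $c(B)b_{12}^{u_2}b_{13}^{u_3}$ to the series that defines $a(p^sS)$.

Let $t$ be the valuation of $b_{12}b_{13}$. If $t$ exceeds a constant, the contribution is negligible, since the $c(B)$ have bounded denominators. Otherwise $4\det B$ is $p$-adically close to $p^sb_{12}b_{13}b$, and $F_{B,p}$ has degree $s+t$ \cite{Kat99}. So $c(B)$ has valuation at least $-2(s+t)$, and the contribution vanishes modulo $p^{h'}$ if $t>0$.

If $t=0$, then over $\Z_p$ the form $B$ is the sum of a hyperbolic plane and a line of valuation $s$. In this case $F_{B,p}(X)=\sum_{i=0}^s(p^2X)^i$. Hence the contribution is
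\begin{equation}\label{eq:contribution}
\mu(p)^s\,(b_{12}b_{13}b)^{\kappa-2}b_{12}^{u_2}b_{13}^{u_3}\cdot\phi(B)\prod_{v\nmid Np}F_{B,v}(\mu(v)v^{-\kappa}).
\end{equation}
For $s=0$ this is $b^{w+1}y(\mathbf c(B))$. Applying it to $\delta S$ proves the first congruence.

Now replace the corner $n_1$ and the block $p^sS$ of $B$ by $p^sn_1$ and $S$. This is the action of a diagonal element of $\GL_2^{(3)}$ that is integral away from $p$. It preserves $F_{B,v}$ for $v\neq p$, and multiplies $\phi(B)$ by the $s$-th power of a root of unity. So \eqref{eq:contribution} gives $a(p^sS)\equiv\rho_1^sa(S)$ for a unit $\rho_1$.

One root $\rho_0$ of $P_p$ is a unit, and the others are divisible by $p^{\kappa-2}$. Thus $P_p(U_p)\sE=0$ gives $(\rho_1-\rho_0)a(S)\equiv0$. Therefore $a'(p^sS)\equiv0$ for $1\leq s\leq3$, while $a'(S)=a(S)$. Dividing by $(p^sb)^{w+1}$ costs at most $p^{3(w+1)}$. The second congruence follows.
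\end{proof}

If $\sE=0$, the lemma proves Theorem \ref{th:reciprocity} with $z_{Q,\delta}=0$. We assume from now on that $\sE\neq0$.

\subsection{The cohomology classes}

Let $X$ be the Siegel threefold whose level $K$ consists of the elements congruent to some $\diag(a,a,1,1)$ modulo $4N_\phi$. We shrink the level of $Y'_Q$ at the primes dividing $2N$ so that it lies in $K$. This multiplies $\pr_Q$ by a nonzero constant.

Put $d=2\kappa+u_2+u_3-6$. Let $\cV$ be the local system of highest weight $(\kappa+u_2+u_3-3,\kappa-3)$, realized in the $d$-th tensor power of $\rH^1$ of the universal abelian surface. We use two known facts, valid at every level.
\begin{itemize}
\item As the weight is regular, $\rH^i(X_{\overline\Q},\cV)=0$ for $i<3$ \cite{LS04}.
\item The last step $\Fil^{d+3}\rH^3_{\mathrm{dR}}(X,\cV)$ of the Hodge filtration is the space of holomorphic forms of the weight of $\sE$ \cite[VI.5]{FC90}.
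\end{itemize}

\begin{lem}\label{le:galois}
There is a Galois subrepresentation $W\subset\rH^3(X_{\overline\Q},\cV)$ with $\sE\in\mathrm D_{\mathrm{dR}}(W)$ and $W^\vee\simeq V_{f_{1,y}}\otimes\eta(d+3)$.
\end{lem}

\begin{proof}
Consider the Hecke eigenspace of $\sE$ in $\rH^3$. By the congruence relation \cite[VII.4]{FC90}, Frobenius at a good prime $v$ is killed there by the polynomial with roots $v^{d+3}/\rho$, for $\rho$ in \eqref{eq:roots}. The last two of these roots have weight $k_1-1<d+3$. They cannot occur in $\rH^3$ of a smooth variety with coefficients of weight $d$. So the quadratic factor given by the first two roots kills Frobenius.

By \cite{BLR91}, the eigenspace is a direct sum of copies of the stated representation. Its $\Fil^{d+3}$ is a line, so $\sE$ lies in a single copy.
\end{proof}

By the vanishing in degrees below $3$, the inclusion of $W$ lifts uniquely to a class in $\rH^3(X_{\Z[1/2Np]},\cV\otimes W^\vee)$. Fix lattices in $\cV$ and $W$, and an integral class $\mathfrak e$ that maps to a nonzero multiple of it. This is the only place where the denominator of the Eisenstein class enters.

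Since $0\leq w\leq\kappa-3$, the branching law for $H\subset\GSp_4$ gives a nonzero map
\begin{equation}\label{eq:branching}
\cV|_H\to(\Sym^{k_2-2}\boxtimes\Sym^{k_3-2})(-w).
\end{equation}
We scale it to be integral. Pull $\mathfrak e$ back to Siegel parahoric level at $Q$ and apply $U_\delta$. Pull the result back to $Y'_Q$ along $h\mapsto hg_Q$, and apply \eqref{eq:branching}. As $Y'_Q$ is an affine surface, the Hochschild--Serre spectral sequence turns this into a class in $\rH^1(\Q,-)$ with values in $\rH^2$ of $Y'_{Q,\overline\Q}$. Finally apply $\pr_Q$.

All these operations are integral. By \eqref{eq:h2}, Lemma \ref{le:galois} and the equality $d+3-w=j$, the result is a class
\[z_{Q,\delta}\in\rH^1(\Q,T_{Q,y}).\]

Put $\sF=g_QU_\delta\sE$, which has coefficients $\mathbf a(\delta S)\zeta^b$. It is a form on a Siegel threefold $\tilde X$ of level prime to $p$ and contained in $\GSp_4(\widehat\Z)$. We choose $\tilde X$ so that it receives the standard map from $Y=Y'_Q$. There is an exact sequence
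\begin{equation}\label{eq:relative}
0\to\rH^2(Y_{\overline\Q},\cV)\xrightarrow{\partial}\rH^3(\tilde X_{\overline\Q},Y_{\overline\Q};\cV)\to\rH^3(\tilde X_{\overline\Q},\cV)\to0.
\end{equation}
Up to a nonzero constant, the rational class $z_{Q,\delta}$ is the extension obtained from \eqref{eq:relative} by pullback to $W$ and pushout.

We use the crystalline comparison theorem in the following form \cite{Bei13,Shi02}. Suppose that a morphism of smooth $\Z_p$-schemes extends to smooth projective compactifications with relative normal crossing boundaries. Then the relative \'etale cohomology of the generic fibers is crystalline. Its $\mathrm D_{\mathrm{cris}}$ is the relative de Rham cohomology, with the Hodge filtration and the Frobenius $\varphi$ of rigid cohomology. This applies to fiber powers of the universal abelian surfaces \cite[VI.1]{FC90}, hence to \eqref{eq:relative}.

\begin{lem}
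We have $z_{Q,\delta}\in\rH^1_\sharp(\Q,T_{Q,y})$.
\end{lem}

\begin{proof}
The class is crystalline at $p$. The quotient $T_{Q,y}/\Fil^\sharp$ has non-positive Hodge--Tate weights. By (A4), it has no nonzero rational crystalline class, and its $\rH^1(\Q_p,-)$ is torsion-free. This gives the condition at $p$.

At $v\nmid pQ$, the Frobenius weights of $T_{Q,y}[1/p]$ are at most $4-\kappa<-2$. So the local class is torsion. The inertia coinvariants of $T_{Q,y}$ are torsion-free, hence the class is unramified.
\end{proof}

\subsection{Proof of Theorem \ref{th:reciprocity}}\label{ss:proof}

\emph{Step 1.} We describe the logarithm. The $\cV$-valued $3$-form $\sF$ restricts to zero on the surface $Y$. So the pair $(\sF,0)$ is a class in $\Fil^{d+3}$ of relative de Rham cohomology.

The Frobenius weights of $W$ differ from those of $\rH^2(Y,\cV)$. Hence the class of $\sF$ also has a lift through the unique $\varphi$-equivariant section over $\mathrm D_{\mathrm{cris}}(W)$. Write the difference of the two lifts as $\partial\omega$, with $\omega\in\rH^2_{\mathrm{dR}}(Y,\cV)$. Up to a nonzero constant, the image of $\omega$ under \eqref{eq:branching} and $\pr_Q$ is the Bloch--Kato logarithm of $z_{Q,\delta}$, evaluated on $\sE$.

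Put $\Pi(Z)=\prod_\rho(1-\rho p^{-d-3}Z)$, the product over the roots of $P_p$. By Lemma \ref{le:galois}, $\Pi(\varphi)$ kills $\mathrm D_{\mathrm{cris}}(W)$. Therefore
\begin{equation}\label{eq:poly}
\Pi(\varphi)(\sF,0)=\partial(\Pi(\varphi)\omega).
\end{equation}

\emph{Step 2.} We pass to an affine open subset. Let $X'$ be the locus in the special fiber of $\tilde X$ where the Hasse invariant and Igusa's cusp form
\[\chi_{12}=(q_{23}+10+q_{23}^{-1})q_2q_3+\cdots\]
are both nonzero. It is affine. The restriction of $\chi_{12}$ to $H$ is $12\,\Delta\otimes\Delta$, where $\Delta$ is the discriminant form. So the ordinary locus $Y^{\mathrm{ord}}$ maps to $X'$.

Division by the canonical subgroup gives compatible overconvergent lifts of Frobenius on $X'$ and $Y^{\mathrm{ord}}$ \cite{AIP15}. On the overconvergent de Rham complex of $\cV$, the map $\varphi$ has a left inverse $\psi$, the normalized trace.

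On $\sF$, the map $\varphi$ acts as $p^{d+3}V_p$, with $\zeta\mapsto\zeta^p$. So $\sF'=\Pi(\varphi)\sF$ has coefficients $\mathbf a'(\delta S)\zeta^b$, and $\psi^4\sF'=0$. By \eqref{eq:poly}, there is an overconvergent $2$-form $\xi$ on $X'$ such that $\nabla\xi=\sF'$ and $\xi|_{Y^{\mathrm{ord}}}$ represents $\pm\Pi(\varphi)\omega$. Write
\[\xi=\xi_0+\xi_1,\qquad\xi_1=\varphi^4\psi^4\xi.\]
Then $\xi_1$ is closed, $\nabla\xi_0=\sF'$, and $\psi^4\xi_0=0$.

Since $\rH^2(\tilde X,\cV)=0$, the group $\rH^2_{\mathrm{rig}}(X',\cV)$ embeds into $\rH^3$ of $\tilde X$ with support in the complement of $X'$. So its Frobenius weights are at least $d+3$ \cite{Ked06}. On the other hand, the ordinary forms that survive $\pr_Q$ are cuspidal, and are old at $p$ because $k_2,k_3>2$. Their classes have weight $d+2$. So $\xi_1$ does not contribute to this part of $\rH^2_{\mathrm{rig}}(Y^{\mathrm{ord}},\cV)$.

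\emph{Step 3.} We compute $\xi_0|_{Y^{\mathrm{ord}}}$ at the standard cusp. Consider Mumford's abelian surface with period matrix $\left(\begin{smallmatrix}q_2&q_{23}\\q_{23}&q_3\end{smallmatrix}\right)$. It is defined over the ring of power series in $q_2,q_3,q_{23}-1$ with $q_2q_3$ inverted, after adjoining roots of order prime to $p$. The form $\chi_{12}$ is a unit there. So forms on $X'$ have expansions in the $p$-adic completion of this ring, each with bounded denominators.

The coefficient of $q_2^{n_2}q_3^{n_3}$ is a bounded series in $q_{23}-1$, that is, a measure on $\Z_p$. Here $q_{23}^b$ is the Dirac measure at $b$. The operator $q_{23}\frac{d}{dq_{23}}$ is multiplication by $b$, and restriction to $Y$ is the total mass. The projector $\varphi^4\psi^4$ keeps the part where $p^4$ divides $n_2,b,n_3$.

In the canonical trivialization of $\cV$, we have
\[\nabla=d+\sn_2\dlog q_2+\sn\dlog q_{23}+\sn_3\dlog q_3.\]
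Here $\sn_2,\sn,\sn_3$ are commuting nilpotent operators, which span the nilradical of a Siegel parabolic subalgebra and lower the Hodge degree by one. Suppose that $p^4$ divides $n_2$ and $n_3$. The corresponding coefficient of $\nabla\xi_0=\sF'$ reads
\begin{equation}\label{eq:koszul}
(b+\sn)\,m+(n_2+\sn_2)\,m_2+(n_3+\sn_3)\,m_3=\pm\sum_b\mathbf a'(\delta S)\zeta^bq_{23}^b.
\end{equation}
The measures $m,m_2,m_3$ are the components of $\xi_0$ up to sign, and $m$ is the component along $\dlog q_2\wedge\dlog q_3$. They are supported on $\Z_p\setminus p^4\Z_p$, because $\psi^4\xi_0=0$. On this set, $b+\sn$ has the bounded inverse $\sum_s(-\sn)^sb^{-s-1}$.

Let $\vartheta$ be the map \eqref{eq:branching}, followed by the projection to the line of coinvariants of $\sn_2$ and $\sn_3$. For reasons of degree, $\vartheta\sn^s$ vanishes on $\Fil^d\cV$ unless $s=w$. The three operators generate $\cV$ from $\Fil^d\cV$, and $\vartheta\neq0$ kills the images of $\sn_2$ and $\sn_3$. So $\vartheta\sn^w$ is nonzero on $\Fil^d\cV$. Comparing weights for the diagonal torus, we see that it is a multiple of the coefficient of $X_2^{u_2}X_3^{u_3}$.

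Apply $\vartheta\circ(b+\sn)^{-1}$ to \eqref{eq:koszul} and take the total mass. The terms with $\sn_2,\sn_3$ vanish. The terms with $n_2,n_3$ tend to zero as $n_2,n_3$ tend to zero $p$-adically. So for a constant $C\neq0$,
\begin{equation}\label{eq:primitive}
e\,\vartheta(\xi_0|_{Y^{\mathrm{ord}}})=C\cdot e\sum_{p^4\nmid b}a'(\delta S)b^{-w-1}\zeta^bq_2^{n_2}q_3^{n_3}.
\end{equation}

\emph{Step 4.} We conclude. By \cite{Col96} in each variable, $e\vartheta$ is the projection of rigid cohomology of $Y^{\mathrm{ord}}$ to its part of $U_p$-slope zero. On the localized de Rham cohomology of $Y_Q$, it kills the unit root subspace of either factor. On holomorphic forms it is ordinary stabilization. Thus it computes the image in $\mathrm D_{\mathrm{cris}}$ of the tensor product of the two ordinary quotients. Together with evaluation on $\sE$, it gives an isomorphism
\[\iota\colon\mathrm D_{\mathrm{cris}}(\gr T_{Q,y})\xrightarrow{\sim}(\bM_Q\otimes_{\Lambda,y}O)[1/p].\]
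Let $\Pi_Q\in O[\Delta_Q][1/p]$ be the scalar by which $\Pi(\varphi)$ acts on this part of the cohomology of $Y_Q$. It has bounded denominator, since $\varphi$ acts there by a fixed power of $p$ times a unit. By Steps 1 and 2, \eqref{eq:primitive} and Lemma \ref{le:congruence}, there is a constant $C'\neq0$ such that
\begin{equation}\label{eq:final}
C'\,\Pi_Q\,\iota(\log z_{Q,\delta})\equiv\delta^{w+1}y(\cL_{Q,\delta})\mod p^{h(y)}.
\end{equation}

It remains to bound the denominator of $\iota\circ\log$ independently of $Q$. Write $\gr T_{Q,y}=M(w+1)$ with $M$ unramified, and put $\mathrm D(M)=(M\otimes\widehat\Z_p^{\mathrm{ur}})^{\rG_{\Q_p}}$. We use two known results.
\begin{itemize}
\item Perrin-Riou's regulator for an unramified module is integral. At the twist $w+1$ it specializes to $\log$, up to $w!$ and the usual Euler factors \cite[\S8.2]{KLZ17}. As $w\geq1$, these factors are fixed powers of $p$ times units. By (A4), every local class lifts to Iwasawa cohomology. So $\log$ maps $\rH^1(\Q_p,M(w+1))$ into $p^{-c}\mathrm D(M)$, with $c$ depending only on $w$.
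\item Ohta's Eichler--Shimura isomorphism identifies $\mathrm D(-)$ of the ordinary quotient with the ordinary forms having integral Fourier expansion. It agrees with the de Rham comparison in each weight \cite{Oht00}, \cite[\S\S7.4, 9.5]{KLZ17}. So $\iota(\mathrm D(M))$ has bounded denominator.
\end{itemize}
Hence $\Log=p^{c(y)}C'\,\Pi_Q\,\iota\circ\log$ is integral for a suitable $c(y)$. After multiplying $z_{Q,\delta}$ by the unit $\delta^{-w-1}$, the congruence \eqref{eq:final} is the assertion of the theorem. \qed

\section{Bounding Selmer groups}\label{ss:4}

\subsection{Removing the auxiliary level}

\begin{lem}\label{le:descent}
For every admissible $Q$, there is a $\Lambda$-linear combination $\cL_Q$ of the $\cL_{Q,\delta}$ whose image under the augmentation $\Lambda_Q\to\Lambda$ is $\cL_\phi$.
\end{lem}

\begin{proof}
Define a $\Lambda$-linear map $\Theta\colon\Lambda[Z_\ell:\ell\in Q]\to\bM_{Q,0}\simeq\Lambda$ as follows. Its value on $\prod Z_\ell^{e_\ell}$ is defined like $\cL_{Q,\delta}$ for $\delta=\prod\ell^{e_\ell}$, but with $\zeta$ replaced by $1$ and at level $\Gamma_0(Q)^2$. The Hecke roots of $f_2$ and of $f_3$ at $\ell\in Q$ are residually distinct. So $\Theta(1)$ is a unit times $\cL_\phi$.

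Let $\alpha_\ell\equiv4$ be the eigenvalue of $U_\ell\otimes U_\ell$ on $\bM_{Q,0}$. The augmentation is the trace to level $\Gamma_0(Q)^2$. On Fourier expansions it replaces $\zeta^b$ by $\prod_\ell(\ell\cdot\mathbf 1_{\ell\mid b}-1)$. Applying $U_\ell\otimes U_\ell$ to the terms with $\ell\mid b$ has the effect of replacing $\delta$ by $\ell\delta$. So the augmentation of $\cL_{Q,\delta}$ is
\[\Theta\Bigl(\prod_{\ell\in Q}(\ell\alpha_\ell^{-1}Z_\ell-1)Z_\ell^{e_\ell}\Bigr).\]

By \eqref{eq:roots}, the polynomials $P_\ell(\ell^{w+1}Z_\ell)$ at geometric points are specializations of one polynomial over $\Lambda$. It is congruent to $(Z_\ell+1)^4$ modulo $\fm$. The map $\Theta$ kills its multiples, by the relation $P_\ell(U_\ell)\sE=0$, Lemma \ref{le:congruence} and \eqref{eq:dense}. As $4\neq-1$ in $\F$, the factor $\ell\alpha_\ell^{-1}Z_\ell-1$ is invertible modulo this polynomial. The lemma follows.
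\end{proof}

\begin{lem}\label{le:sign}
Suppose that $\pi$ is not a unit. The critical points of $\Lambda_Q/\pi$ that are crystalline at $p$ all have the same root number, independent of $Q$. If it is $-1$, then $\pi$ divides $\cL_Q$.
\end{lem}

\begin{proof}
The local root number is $-1$ at infinity. It is $+1$ at $p$ and at the primes of $Q$, where the local representations are principal series. At $v\mid N$ the restriction to inertia is constant, so the local root number is the value of a unit of $\Lambda_Q$. Being a sign, it is determined by its residue in $\F$.

At such a point, $\cL_{Q,\delta}$ is a multiple of Garrett's integral at the center for some section. The local integrals converge there, as the local representations are tempered. So $\cL_{Q,\delta}$ vanishes whenever the central $L$-value does. These points are Zariski dense in the spectrum of the reduced ring $\Lambda_Q/\pi$.
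\end{proof}

\subsection{Proof of Theorem \ref{th:main}}

By Theorem \ref{th:reciprocity} and linearity, the elements $\cL_Q$ satisfy the hypothesis of Theorem \ref{th:criterion}, with $\mathcal Y$ the set of geometric points. So $D$ divides $\cL_\infty$, and $\det A^+=\pi_0D$ divides $\pi_0\cL_\infty$.

Suppose that $\pi_0\neq1$ and that $\bT$ is not exceptional. Then $\pi\mid\cL_\infty$ by Lemma \ref{le:sign}. Since $\pi\nmid D$, we get $\det A^+\mid\cL_\infty$ in this case as well.

Now put $t_1=\dots=t_m=0$. By Lemma \ref{le:descent}, $\cL_\infty$ becomes $\cL_\phi$. By Lemma \ref{le:matrix}, $\det A^+$ becomes a unit times $\det A_\emptyset^+$. So $\det A_\emptyset^+$ divides $\cL_\phi$, or $\pi\cL_\phi$ in the exceptional case.

Some critical point lies in the region of absolute convergence. At every critical point, the factor at $p$ in Proposition \ref{pr:hy} is nonzero, since by (A4) the representation $\Fil^+V_x$ has no subquotient $\overline\Q_p(1)$. So by Lemma \ref{le:test}, some $\cL_\phi$ is nonzero. Hence $\det A_\emptyset^+\neq0$. It follows that $\cX$ is torsion, with characteristic ideal generated by $\det A_\emptyset^+$. \qed

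\subsection{Bloch--Kato Selmer groups}

\begin{proof}[Proof of Corollary \ref{co:bk}]
At a critical point, $\Fil^+V_x$ is the part with positive Hodge--Tate weights. By (A4), we have $\rH^1_f(\Q_p,V_x)=\rH^1(\Q_p,\Fil^+V_x)$, and similarly for the dual. So both Bloch--Kato Selmer groups have dimension equal to the corank of $x(A_\emptyset^+)$.

Along the cyclotomic line, $\det A_\emptyset^+$ vanishes at $x$ to order at least this corank. The element $\pi$ vanishes to order one if $V_x$ is self-dual, and is nonzero otherwise. This gives (2) and the last assertion.

For (1), the functional equation allows us to replace $V_x$ by $V_x^\vee(1)$, and Assumption \ref{as:main} is preserved. So we may assume $\kappa\geq2$. By purity, the Euler factors at the primes dividing $Np$ then have no pole at $0$. Thus $L^{(Np)}(V_x,0)\neq0$. By Proposition \ref{pr:hy} and Lemma \ref{le:test}, we have $x(\cL_\phi)\neq0$ for some $\phi$. Now apply (2).
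\end{proof}

\begin{proof}[Proof of Corollary \ref{co:elliptic}]
Let $f_i$ be a minimal twist of the newform of $E_i$, absorb the twisting characters into $\chi$, and take $j=2$. Write $a_i$ for the trace of Frobenius of $E_i$ at $p$. Consider the primes $p$ such that
\[a_i\notin\{0,1,-1\},\qquad a_{i'}a_{i''}\not\equiv\pm a_i\bmod p\qquad\text{whenever }\{i,i',i''\}=\{1,2,3\}.\]
By the Hasse bound, any other large prime satisfies one of finitely many equations $a_i=c$ or $a_{i'}a_{i''}\pm a_i=cp$, with $|c|\leq4$. The monodromy group of $E_1\times E_2\times E_3$ is the connected group $\GL_2^{(3)}$, and each equation defines a proper closed subset of it. So the primes considered have density one.

Condition (A1) holds at these primes. Condition (A2) holds for large $p$ by \cite{Ser72} and Goursat's lemma. As $a_i^2\not\equiv1$, the deformations in (A3) are finite flat at $p$. For large $p$ they are also minimally ramified, and then they are trivial by \cite{DFG04}. The other conditions in (A3) exclude finitely many primes. Let $\mathcal P$ be the set that remains when the character $\chi$ of the corollary is trivial. A given $\chi$ of conductor prime to $p$ excludes finitely many more primes.

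The Jordan--H\"older factors of $\bar T$ at $p$ on which inertia acts trivially or cyclotomically are twists of $\F$ or $\F(1)$ by unramified characters. These take the value $\chi(p)(a_i/a_{i'}a_{i''})^{\pm1}$ on Frobenius. So (A4) holds when $\chi(p)=\pm1$.

Finally, the characters of $p$-power order and conductor are critical points of the family with trivial $\chi$. Both assertions now follow from Corollary \ref{co:bk}. In (2) we also use Lemma \ref{le:parity}, which shows that $\dim_\F\cX/\fm\cX$ and $\dim\rH^1_f(\Q,\mathsf M_p)$ have the same parity.
\end{proof}

\begin{thebibliography}{HKM26}

\bibitem[AIP15]{AIP15} F.~Andreatta, A.~Iovita, V.~Pilloni, \emph{$p$-adic families of Siegel modular cuspforms}, Ann. of Math. 181 (2015).

\bibitem[Bei13]{Bei13} A.~Beilinson, \emph{On the crystalline period map}, Camb. J. Math. 1 (2013).

\bibitem[BDP13]{BDP13} M.~Bertolini, H.~Darmon, K.~Prasanna, \emph{Generalized Heegner cycles and $p$-adic Rankin $L$-series}, Duke Math. J. 162 (2013).

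\bibitem[BSV22]{BSV22} M.~Bertolini, M.~A.~Seveso, R.~Venerucci, \emph{Reciprocity laws for balanced diagonal classes}, Ast\'erisque 434 (2022).

\bibitem[BSY92]{BSY92} S.~B\"ocherer, T.~Satoh, T.~Yamazaki, \emph{On the pullback of a differential operator and its application to vector valued Eisenstein series}, Comment. Math. Univ. St. Pauli 41 (1992).

\bibitem[BLR91]{BLR91} N.~Boston, H.~W.~Lenstra, K.~Ribet, \emph{Quotients of group rings arising from two-dimensional representations}, C. R. Acad. Sci. Paris 312 (1991).

\bibitem[BS26]{BS26} A.~Burungale, M.~Sangiovanni Vincentelli, \emph{Theta classes on modular curves and Euler systems I, II}, arXiv:2612.00677, arXiv:2612.04472.

\bibitem[Col96]{Col96} R.~Coleman, \emph{Classical and overconvergent modular forms}, Invent. Math. 124 (1996).

\bibitem[DR17]{DR17} H.~Darmon, V.~Rotger, \emph{Diagonal cycles and Euler systems II}, J. Amer. Math. Soc. 30 (2017).

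\bibitem[DFG04]{DFG04} F.~Diamond, M.~Flach, L.~Guo, \emph{The Tamagawa number conjecture of adjoint motives of modular forms}, Ann. Sci. \'Ecole Norm. Sup. 37 (2004).

\bibitem[FC90]{FC90} G.~Faltings, C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[Fla90]{Fla90} M.~Flach, \emph{A generalisation of the Cassels--Tate pairing}, J. Reine Angew. Math. 412 (1990).

\bibitem[Gar84]{Gar84} P.~Garrett, \emph{Pullbacks of Eisenstein series; applications}, in: Automorphic forms of several variables, Progr. Math. 46, 1984.

\bibitem[Gar87]{Gar87} P.~Garrett, \emph{Decomposition of Eisenstein series: Rankin triple products}, Ann. of Math. 125 (1987).

\bibitem[Gre94]{Gre94} R.~Greenberg, \emph{Iwasawa theory and $p$-adic deformations of motives}, in: Motives, Proc. Sympos. Pure Math. 55, 1994.

\bibitem[HY]{HY} M.-L.~Hsieh, S.~Yamana, \emph{Four-variable $p$-adic triple product $L$-functions and the trivial zero conjecture}, arXiv:1906.10474.

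\bibitem[HKM26]{HKM26} T.-H.~Huang, A.~Kazi, L.~Marannino, \emph{New perspectives on $p$-adic regulator formulae}, arXiv:2601.05406.

\bibitem[Kato04]{Kato04} K.~Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004).

\bibitem[Kat99]{Kat99} H.~Katsurada, \emph{An explicit formula for Siegel series}, Amer. J. Math. 121 (1999).

\bibitem[Ked06]{Ked06} K.~Kedlaya, \emph{Fourier transforms and $p$-adic `Weil II'}, Compos. Math. 142 (2006).

\bibitem[KLZ17]{KLZ17} G.~Kings, D.~Loeffler, S.~L.~Zerbes, \emph{Rankin--Eisenstein classes and explicit reciprocity laws}, Camb. J. Math. 5 (2017).

\bibitem[LS04]{LS04} J.-S.~Li, J.~Schwermer, \emph{On the Eisenstein cohomology of arithmetic groups}, Duke Math. J. 123 (2004).

\bibitem[Liu16]{Liu16} Y.~Liu, \emph{Hirzebruch--Zagier cycles and twisted triple product Selmer groups}, Invent. Math. 205 (2016).

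\bibitem[Liu19]{Liu19} Y.~Liu, \emph{Bounding cubic-triple product Selmer groups of elliptic curves}, J. Eur. Math. Soc. 21 (2019).

\bibitem[LZ20]{LZ20} D.~Loeffler, S.~L.~Zerbes, \emph{Euler systems with local conditions}, Adv. Stud. Pure Math. 86 (2020).

\bibitem[LZ]{LZ} D.~Loeffler, S.~L.~Zerbes, \emph{On $p$-adic regulators for $\GSp(4)\times\GL(2)$ and $\GSp(4)\times\GL(2)\times\GL(2)$}, arXiv:2011.15098.

\bibitem[MS]{MS} A.~Morgan, A.~Smith, \emph{The Cassels--Tate pairing for finite Galois modules}, preprint, 2021.

\bibitem[Nek06]{Nek06} J.~Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque 310 (2006).

\bibitem[Oht00]{Oht00} M.~Ohta, \emph{Ordinary $p$-adic \'etale cohomology groups attached to towers of elliptic modular curves II}, Math. Ann. 318 (2000).

\bibitem[PSR87]{PSR87} I.~Piatetski-Shapiro, S.~Rallis, \emph{Rankin triple $L$ functions}, Compositio Math. 64 (1987).

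\bibitem[SS]{SS} M.~Sangiovanni Vincentelli, C.~Skinner, \emph{An Euler system for the adjoint of a modular form}, preprint.

\bibitem[Ser72]{Ser72} J.-P.~Serre, \emph{Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. 15 (1972).

\bibitem[Shi02]{Shi02} A.~Shiho, \emph{Crystalline fundamental groups II: log convergent cohomology and rigid cohomology}, J. Math. Sci. Univ. Tokyo 9 (2002).

\bibitem[Shim97]{Shi97} G.~Shimura, \emph{Euler products and Eisenstein series}, CBMS Regional Conference Series 93, 1997.

\bibitem[Swe]{Swe} N.~Sweeting, \emph{Kolyvagin's conjecture and patched Euler systems in anticyclotomic Iwasawa theory}, arXiv:2012.11771.

\bibitem[TW95]{TW95} R.~Taylor, A.~Wiles, \emph{Ring-theoretic properties of certain Hecke algebras}, Ann. of Math. 141 (1995).

\bibitem[Wan]{Wan} H.~Wang, \emph{Arithmetic level raising on triple product of Shimura curves and Gross--Kudla--Schoen diagonal cycles I, II}; part II is arXiv:2004.14916.

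\end{thebibliography}

\end{document}
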